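# Which objects does a superlens cloak?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milton and Nicorovici suggested in 2006 that, as its loss tends to zero, a slab superlens of thickness $d$ cloaks every bounded object lying within distance $d/2$ of it. We disprove this for the scalar wave model, in two and three dimensions and at every frequency, and we determine what happens instead. In the plane, a connected dielectric object is either perfectly cloaked or perfectly imaged, and an obstacle problem decides which. The answer depends only on the shape and position of the object. The same criterion holds for the quasistatic cylindrical superlens, and in three dimensions for convex bodies of revolution about an axis normal to the slab.

## 1. Introduction

### 1.1 The problem and earlier results

Milton and Nicorovici [11] proved that a polarizable dipole near a superlens becomes invisible as the loss $\delta$ tends to $0$. For a slab of thickness $d$, this happens in the *cloaking region*, within distance $d/2$ of the slab. They suggested that "it may be the case that any object of finite extent lying entirely within the cloaking region of the slab lens will be cloaked" (see [10, §4]). The best previous results on bodies are the following.

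- Bruno and Lintner [5] studied the cylindrical lens numerically and observed only partial cloaking. It was concluded in [12] that a dielectric body in the cloaking region is neither perfectly cloaked nor perfectly imaged.
- Bouchitté and Schweizer [4] proved cloaking of an inclusion whose radius tends to $0$ with $\delta$.
- H.-M. Nguyen [14] proved perfect cloaking of a fixed object contained in a sufficiently small neighbourhood of a point on the surface of a cylindrical lens. He also obtained finite-frequency and three-dimensional variants. In [15] he treated Maxwell's equations and objects in a thin neighbourhood of a curve on the surface of the lens.

Much more is known for prescribed sources, which do not react to the field [1, 3, 9]. To my knowledge, no bounded body inside the cloaking region of the slab had been proved to remain visible, and no necessary and sufficient condition was known for either lens.

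### 1.2 Setting

Let $n\in\{2,3\}$ and $k\ge0$, and write $z=(x,y)\in\mathbb R\times\mathbb R^{n-1}$. The lens is $\{-d<x<0\}$, and $S=\{0<x<d\}$.

A *shape* is a bounded Lipschitz open set $D$ with $\overline D\subset S$ and $\mathbb R^n\setminus\overline D$ connected. An *object* is a shape together with a real $\sigma\in L^\infty(D)$ and a real symmetric matrix $a\in L^\infty(D)$ such that, for some $c>0$,

$$a\ge(1+c)I\ \text{ in }D\qquad\text{or}\qquad cI\le a\le(1-c)I\ \text{ in }D. \tag{1.1}$$

If $n=3$ and $k>0$, we also assume that $a$ is Lipschitz.

Let $f\in L^2$ have compact support in $\{x>d\}$, with $\int f=0$ if $k=0$. We study the outgoing solution, defined in §2, of

$$\nabla\cdot(a_\delta\nabla u_\delta)+k^2\sigma_\delta u_\delta=-f,\qquad 
(a_\delta,\sigma_\delta)=\begin{cases}(sI,s')&\text{in the lens},\\ (a,\sigma)&\text{in }D,\\ (I,1)&\text{elsewhere.}\end{cases} \tag{1.2}$$

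Here $s=-1-i\delta+O(\delta^2)$ and $s'=-1+i\delta+O(\delta^2)$ are constants. This includes the usual lens $\varepsilon=\mu=-1+i\delta$, with $s=1/\varepsilon$ and $s'=\mu$.

For a union $D'$ of components of $D$, let $u^{D'}$ be the outgoing solution with no lens and with only the part $D'$ of the object present. We say that **the observer sees $D'$** if (1.2) is uniquely solvable for small $\delta$ and, for every $f$, as $\delta\to0$,

- $u_\delta-u^{D'}\to0$ locally uniformly in $\{x>d/2\}\setminus\overline D$;
- $u_\delta(x-2d,y)\to u^{D'}(x,y)$ locally uniformly in $\{x<0\}$.

The object is **cloaked** if the observer sees $\emptyset$, and **perfectly imaged** if the observer sees $D$. These two cases exclude each other, by Lemma 7(d).

### 1.3 Results

Put $W_0=1-2x/d$, so that the cloaking region is the part of $S$ where $W_0>0$. For a planar shape $D$, call a subharmonic function $\phi$ on $S$ *admissible* if $\phi\le W_0$ in $S$ and $\phi\le0$ in $D$. Define

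$$W=\sup\{\phi:\ \phi\text{ admissible}\}. \tag{1.3}$$

On each component of $D$, either $W\equiv0$ or $W<0$ (Lemma 9). We call the component *hidden* in the first case and *exposed* in the second.

Recall that $k$ is a *transmission eigenvalue* of a component if the equations $\nabla\cdot(a\nabla u)+k^2\sigma u=0$ and $\Delta v+k^2v=0$ have a nonzero pair of $H^1$ solutions there with the same Cauchy data.

**Theorem 1.** *Let $n=2$ and $k\ge0$.*

*(a) A connected object is cloaked if it is hidden, and perfectly imaged if it is exposed.*

*(b) For a general object, the observer sees exactly the union of the exposed components. If $k>0$ and both kinds of component occur, we assume here that $k$ is not a transmission eigenvalue of a hidden component.*

*(c) Let $V$ be the bounded harmonic function in $S\setminus\overline D$ that equals $1$ on $\{x=0\}$, $0$ on $\partial D$, and $-1$ on $\{x=d\}$. All components are hidden if and only if $V$, extended by zero, is subharmonic in $S$. For smooth $\partial D$ with outward normal $\nu$, this means*

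$$\partial_\nu V\ge0\quad\text{on }\partial D.$$

The borderline case, in which $\partial_\nu V\ge 0$ has zeros, is therefore cloaked.

**Theorem 2.** *Let $n=3$ and $k\ge0$.*

*(a) If the projection of $D$ to the $(x,y_1)$-plane lies in a planar shape all of whose components are hidden, the object is cloaked.*

*(b) Let $D^*=\{(x,t):x\in J,\ |t|<r(x)\}$ be a connected exposed planar shape, where $J$ is an interval and $r>0$. If $D$ is connected and contains the solid $\{x\in J,\ |y|<r(x)\}$, the object is perfectly imaged.*

In particular, such a solid of revolution is cloaked if its meridian section is hidden, and is perfectly imaged otherwise.

**Corollary 3.** *Let $n\in\{2,3\}$ and $k\geq 0$.*

*(a) Every point of the cloaking region has a neighbourhood, independent of $k$, in which every object is cloaked.*

*(b) A connected object containing a closed segment ($n=2$) or a closed flat disc ($n=3$) of diameter $3d$ parallel to the lens is perfectly imaged, however close to the lens it lies.*

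*(c) Fix $\gamma>0$, and let $D$ be a ball of radius $\rho$ centred on $x=d/2-\gamma\rho\log(d/\rho)$. For all small $\rho$, the object is cloaked if $\gamma>2$ and perfectly imaged if $\gamma<2$.*

Parts (b) and (c) disprove the conjecture. There are convex counterexamples arbitrarily close to the lens, and there are arbitrarily small ones.

**Theorem 4.** *Let $n=2$ and $k=0$, and replace the slab by the shell $r_1<|\zeta|<r_2$. Theorem 1 and Corollary 3(a),(c) hold in the coordinates $\zeta=r_2e^{x+iy}$, with $d=\log(r_2/r_1)$.*

Here $S$ is the annulus $r_2<|\zeta|<r_2^2/r_1$, and the line $x=d/2$ is the critical circle $|\zeta|=(r_2^3/r_1)^{1/2}$ of [11].

We do not treat contrasts of indefinite sign or the three-dimensional Maxwell system. For these, the results of [14, 15] are not superseded. Theorem 2 does not classify all three-dimensional shapes.

### 1.4 Method

We use the mechanism by which Nguyen and Nguyen [16], building on [13], justified cloaking by complementary media. Dissipation bounds the resonant fields by $\delta^{-1/2}$, and fields reflected across the faces of the lens agree up to $\delta^{1/2}$. A three spheres inequality *whose exponent does not depend on the frequency* interpolates between these two levels. Where the exponent exceeds $1/2$, the localized singularity can be removed.

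We add a third level: the source induced in the object is $O(1)$. We then replace the radial weight by the extremal weight $W$ for these three levels. Up to lower-order factors, the localized singularity $g$ and the mismatch $q$ between the object's field and its image satisfy

$$|g|\lesssim\delta^{-W/2},\qquad |q|\lesssim\delta^{W/2}.$$

The first bound gives imaging and the second gives cloaking. The criterion is sharp because the same function occurs in both.

Throughout, $C$ and $c$ are positive constants independent of $\delta$ and of the sequence index $j$.

## 2. The lens

A *free solution* is a solution of $(\Delta+k^2)v=0$. Let $G$ be convolution with the outgoing fundamental solution of $-(\Delta+k^2)$, which is the Newtonian one if $k=0$. We write $\langle F,\phi\rangle$ for the bilinear pairing and put $(\phi,F)=\overline{\langle F,\bar\phi\rangle}$.

A *source* is an $F\in H^{-1}(\mathbb R^n)$ supported in $\overline D$, and $\|F\|$ is its $H^{-1}$ norm. If $k=0$, we require it to have mean zero on each component of $\overline D$.

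For $\xi\in\mathbb R^{n-1}$, let $\kappa=(|\xi|^2-k^2)^{1/2}\in[0,\infty)\cup-i[0,k]$. We absorb the factor $(2\pi)^{1-n}$ into $d\xi$. To the left of the support of $F$,

$$GF=\int A_F(\xi)e^{\kappa x+i\xi\cdot y}\,d\xi,\qquad A_F=\frac{\langle F,e^{-\kappa x-i\xi\cdot y}\rangle}{2\kappa}. \tag{2.1}$$

Since $\overline D\subset\{x>0\}$,

$$|A_F|\le C\|F\|\,|\kappa|^{-1}e^{-c|\xi|}. \tag{2.2}$$

If $k=0$, the factor $|\kappa|^{-1}$ can be omitted.

Call $F$ *non-radiating* if $GF=0$ outside $\overline D$. This is equivalent to $A_F=0$: one direction is integration by parts, and the other is (2.1) with analytic continuation.

The lens turns an incoming wave $e^{\kappa x+i\xi\cdot y}$ into a reflected wave $\mathsf R e^{-\kappa x+i\xi\cdot y}$ and a transmitted wave $\mathsf Te^{\kappa(x+2d)+i\xi\cdot y}$. With $\kappa_s^2=|\xi|^2-k^2s'/s$, the transmission conditions give

$$\mathsf R=\frac{(\kappa^2-s^2\kappa_s^2)\sinh\kappa_sd}{\kappa_s\,\mathcal D},\qquad 
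\mathsf T=\frac{2s\kappa e^{-\kappa d}}{\mathcal D},$$

$$\mathcal D=(\kappa^2+s^2\kappa_s^2)\frac{\sinh\kappa_sd}{\kappa_s}+2s\kappa\cosh\kappa_sd .$$

Put $m(\xi)=\min(\delta e^{2d|\xi|},\delta^{-1})$.

**Lemma 5.** *For small $\delta$:*

- *$c\,m\le\operatorname{Im}\mathsf R\le|\mathsf R|\le Cm$ when $|\xi|>k+1$;*
- *$|\mathsf R|\le C\delta/(|\kappa|+\delta)$ when $|\xi|\le k+1$;*
- *$|\mathsf T|\le C$, and $\mathsf T\to1$ almost everywhere as $\delta\to0$.*

*Proof.* We have $\kappa_s^2=\kappa^2+2ik^2\delta+O(k^2\delta^2)$. Suppose that $|\xi|>k+1$, or that $k=0$ and $\xi\neq0$. Then $b=|\xi|^2/(2\kappa^2)$ is bounded above and below. Uniformly in $\xi$,

$$\kappa_s=\kappa+O(k^2\delta),\qquad \vartheta:=\frac{\kappa+s\kappa_s}{\kappa-s\kappa_s}=-i\delta b\,(1+O(\delta)).$$

Since $2\kappa_s\mathcal D=-(\kappa-s\kappa_s)^2e^{-\kappa_sd}(1-\vartheta^2e^{2\kappa_sd})$, we obtain

$$\mathsf R=\frac{i\delta b\,(e^{2\kappa d}-1)}{1+\delta^2b^2e^{2\kappa d}}(1+O(\delta)),\qquad 
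\mathsf T=\frac{1+O(\delta)}{1+\delta^2b^2e^{2\kappa d}}.$$

As $0\le|\xi|-\kappa\le k$, the claims follow in this range.

Now let $k>0$ and $|\xi|\le k+1$. The function $\mathcal D$ is entire in $(\kappa,\kappa_s^2,s)$. It equals $-2\kappa e^{-\kappa d}$ at $\delta=0$, and it equals $2ik^2d\delta+O(\delta^2)$ at $\kappa=0$. Hence

$$\mathcal D=-2e^{-\kappa d}(\kappa-ik^2d\delta)+O(\delta|\kappa|+\delta^2).$$

Our choice of branch gives $|\mathcal D|\ge c(|\kappa|+\delta)$. Since $\mathsf R\mathcal D=O(\delta)$, the claims follow. ∎

Define the reflected field and a measure of the dissipation by

$$R_\delta F=\int\mathsf RA_Fe^{-\kappa x+i\xi\cdot y}d\xi,\qquad 
E_\delta(F)^2=\int_{|\xi|>k+1}m\,|\xi|\,|A_F|^2d\xi .$$

We have $\delta/(|\kappa|+\delta)\le(\delta/|\kappa|)^{1/2}$, and $|\kappa|^{-3/2}$ is locally integrable if $k>0$. With (2.2), this gives for all $k\ge0$

$$\int_{|\xi|\le k+1}\big(|A_F|+\delta^{-1/2}|\mathsf RA_F|\big)\,d\xi\le C\|F\|. \tag{2.3}$$

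The frequencies $|\xi|>k+1$ contribute $\int2\kappa\mathsf R|A_F|^2d\xi$ to $(R_\delta F,F)$. Therefore

$$\begin{aligned}\operatorname{Im}(R_\delta F,F)&\ge cE_\delta(F)^2-C\delta^{1/2}\|F\|^2,\\ 
|(R_\delta F,F)|&\le CE_\delta(F)^2+C\delta^{1/2}\|F\|^2.\end{aligned} \tag{2.4}$$

We use the same notation for $f$. At high frequencies, $|A_f|\le Ce^{-(d+c)|\xi|}$ and $m\le e^{d|\xi|}$. By dominated convergence, $R_\delta f\to0$ uniformly in $\{x\ge0\}$, together with its derivatives.

A field $u\in H^1(D)$ induces the source $F[u]$ given by

$$\langle F[u],\phi\rangle=-\int_D(a-I)\nabla u\cdot\nabla\phi+k^2\int_D(\sigma-1)u\phi .$$

As usual for a layered medium, an *outgoing solution* of (1.2) is one that equals the field radiated by $f+F[u_\delta]$ in the presence of the lens. Thus

$$u_\delta=(G+R_\delta)(f+F[u_\delta])\quad\text{in }\{x>0\}, \tag{2.5}$$

and $u_\delta$ is continued through the lens mode by mode.

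Put $\tau=\frac12\log(1/\delta)$ and $N=2\tau/d$. For a source $F$, define

$$p=\int_{|\xi|\le N}A_Fe^{\kappa x+i\xi\cdot y}d\xi,\qquad q=GF-p. \tag{2.6}$$

The function $p$ is an entire free solution. It is essentially the image of $F$ formed by the lens.

**Lemma 6.** *Let $\|F\|+E_\delta(F)\le1$, with $\delta$ small. For each fixed $l\ge0$ and all $x\ge0$,*

$$\int(1+|\xi|)^l\,|\mathsf RA_Fe^{-\kappa x}|\,d\xi\le C\tau^Ce^{\tau\max(W_0,-1)}. \tag{2.7}$$

*Moreover,*

$$|q|+|\nabla q|\le C\tau^Ce^{-\tau W_0}\quad\text{at points of }S\text{ within }2/\tau\text{ of }\partial S. \tag{2.8}$$

*Proof.* For $x\le2/\tau$, the function $q$ is the integral in (2.1) restricted to $|\xi|>N$. Fix a large $K>2/d$. By (2.2), the frequencies $|\xi|>K\tau$ contribute $O(e^{-\tau})$ to this integral, to its gradient, and to (2.7).

By (2.3), the frequencies $|\xi|\le k+1$ contribute $O(e^{-\tau})$ to (2.7), and $O(1)$ to $p$ and $\nabla p$ in $S$.

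On the remaining range, Cauchy–Schwarz gives $\int(1+|\xi|)^lm^{1/2}|A_F|\,d\xi\le C\tau^C$. Now use

$$m^{1/2}e^{-x|\xi|}\le e^{\tau\max(W_0,-1)},\qquad 
m^{-1/2}=\begin{cases}e^{\tau-d|\xi|},&|\xi|\le N,\\ e^{-\tau},&|\xi|\ge N,\end{cases}$$

and the boundedness of $GF$ and $\nabla GF$ near $x=d$. ∎

## 3. The object

Let $\mathcal H\subset H^1(D)$ be the space of free solutions, with the $H^1$ norm. For $v\in\mathcal H$, the equation

$$u=v+GF[u]\quad\text{in }D$$

has a unique solution, which depends continuously on $v$. Indeed, it says that $w=GF[u]$ is the outgoing solution of

$$\nabla\cdot(a\nabla w)+k^2\sigma w=-F[v]\quad\text{in }\mathbb R^n, \tag{3.1}$$

where $(a,\sigma)$ is extended by $(I,1)$. For $k=0$, this problem is well posed by Lax–Milgram. For $k>0$, it is well posed by the Fredholm alternative, Rellich's lemma and unique continuation. Unique continuation holds for Lipschitz $a$, and in the plane for bounded measurable elliptic $a$ [2].

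Set $\Lambda v=F[u]$ and $\mathcal N=\{v\in\mathcal H:\Lambda v\text{ is non-radiating}\}$. The following properties are of the kind used in the factorization method [8].

**Lemma 7.**

*(a) $\operatorname{Im}(v,\Lambda v)\le0$.*

*(b) If $v_j\rightharpoonup0$ in $\mathcal H$ and $(v_j,\Lambda v_j)\to0$, then $v_j\to0$ strongly.*

*(c) If $v_0\in\mathcal N$ and $v\in\mathcal H$, then $(v_0,\Lambda v)=0$.*

*(d) The space $\mathcal N$ is finite-dimensional, and $u^D\ne u^\emptyset$ in $\{x>d\}$ for some $f$. If $k=0$, then $\mathcal N$ consists of the locally constant functions, and $\Lambda$ vanishes on it.*

*Proof.* With $F=\Lambda v$, we have $(v,F)=(u,F)-(GF,F)$. The first term is real. Also $\operatorname{Im}(GF,F)\ge0$, since this is the radiated power. This proves (a).

For (b), put $P_j=1_D(a-I)\nabla u_j$. We have $u_j\to0$ in $L^2(D)$. The operator $G$ differs from the Newtonian potential by a compact operator from sources to $H^1(D)$. Hence

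$$-(v_j,\Lambda v_j)=\int_D(a-I)^{-1}P_j\cdot\overline{P_j}+\|\Pi P_j\|_{L^2}^2+o(1), \tag{3.2}$$

where $\Pi$ is the orthogonal projection onto gradients in $L^2(\mathbb R^n)^n$.

By (1.1), either $(a-I)^{-1}\ge c'I$ or $(a-I)^{-1}\le-(1+c')I$, with $c'>0$. In both cases (3.2) forces $P_j\to0$. Thus $u_j\to0$ in $H^1(D)$, and so $v_j=u_j-GF[u_j]\to0$.

For (c), note that the form

$$\langle\Lambda v,v'\rangle=\langle F[u],u'\rangle-\langle F[u],GF[u']\rangle$$

is symmetric. If $v_0\in\mathcal N$, then $w=G\Lambda v_0$ belongs to $H^1_0(D)$. Conjugating (3.1) shows that $G\Lambda\bar v_0=\bar w$. Hence

$$\langle\Lambda v,\bar v_0\rangle=\langle\Lambda\bar v_0,v\rangle=\int_D(\nabla\bar w\cdot\nabla v-k^2\bar wv)=0.$$

By (b) and (c), $\mathcal N$ contains no infinite orthonormal sequence. The fields $Gf|_D$ span an infinite-dimensional space, so one of them lies outside $\mathcal N$. Its scattered field is analytic outside $\overline D$ and so cannot vanish throughout $\{x>d\}$.

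Finally, if $k=0$, the identity (3.2) holds for every $v$ with no error term. By (c), $v\in\mathcal N$ then implies $\nabla u=0$, so $\Lambda v=0$ and $v=u$. The converse is clear. ∎

**Proposition 8.** *Split the components of $D$ into two groups, with unions $D^0$ and $D^1$. Assume the following whenever $\delta_j\to0$ and $F_j\rightharpoonup F$ are sources with $E_{\delta_j}(F_j)$ bounded.*

*(P1) The part $F^0$ of $F$ on $\overline{D^0}$ satisfies $GF^0=0$ outside $\overline{D^0}$.*

*(P2) If $\nabla R_{\delta_j}F_j$ converges weakly in $L^2(D)$, the limit vanishes in $D^1$.*

*If $k>0$ and both groups are nonempty, assume also that $k$ is not a transmission eigenvalue of a component of $D^0$. Then the observer sees $D^1$.*

*Proof.* In terms of $v=u_\delta-GF[u_\delta]\in\mathcal H$, equation (2.5) reads

$$v=h+R_\delta\Lambda v, \tag{3.3}$$

with $h=(G+R_\delta)f$. We study (3.3) for general $h\in\mathcal H$.

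Let $\mathcal N_0=\mathcal N$ if $k=0$ or $D^1=\emptyset$, and let $\mathcal N_0=\{0\}$ otherwise. Let $v'$ be the projection of $v$ onto $\mathcal N_0^\perp$, and put $F=\Lambda v'$. The source $\Lambda v-F$ is non-radiating, so $v=h+R_\delta F$. By Lemma 7(c),

$$(v',\Lambda v')=(h,F)+(R_\delta F,F).$$

Taking imaginary parts and using Lemma 7(a) and (2.4), we bound $E_\delta(F)^2$. The second inequality in (2.4) then bounds the left side. The result is

$$E_\delta(F)^2+|(v',\Lambda v')|\le C\|h\|\|v'\|+C\delta^{1/2}\|v'\|^2. \tag{3.4}$$

*Step 1: weak limits.* Consider solutions of (3.3) with $\delta_j\to0$, $h_j\to h$ and $v_j'\rightharpoonup v'$. Then $F_j\rightharpoonup F=\Lambda v'$, and $E_{\delta_j}(F_j)$ is bounded by (3.4).

If $D^1\ne\emptyset$, the elements of $\mathcal N_0$ are locally constant, so $\nabla R_{\delta_j}F_j=\nabla(v_j'-h_j)$. By (P2), $v'-h$ is locally constant in $D^1$. If $k>0$, it is therefore zero there.

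Write $F=F[u]=F^0+F^1$. By (P1), $u=v'+GF^1$ in $D^1$. Hence $F^1=\Lambda^1v'=\Lambda^1h$, where $\Lambda^1$ is the operator $\Lambda$ for the object $D^1$ alone. Thus

$$F-\Lambda^1h\ \text{ is non-radiating.} \tag{3.5}$$

We claim that $h=0$ implies $v'=0$. By (3.5), $v'\in\mathcal N$, which proves the claim if $\mathcal N_0=\mathcal N$. Otherwise $k>0$ and $v'=0$ in $D^1$. On each component of $D^0$, the pair $(u,v')$ has equal Cauchy data, because $GF$ vanishes outside $\overline D$. So it is zero by hypothesis.

*Step 2: the a priori bound.* For small $\delta$, every solution of (3.3) satisfies

$$\|v'\|\le C\|h\|.$$

Otherwise there are solutions with $\delta_j\to0$, $h_j\to0$ and $\|v_j'\|=1$. By Step 1, $v_j'\rightharpoonup0$. By (3.4) and Lemma 7(b), $v_j'\to0$ strongly, a contradiction.

In particular, $h=0$ implies $v=R_\delta\Lambda v'=0$. Since $R_\delta\Lambda$ is compact on $\mathcal H$, equation (3.3) is uniquely solvable.

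*Step 3: convergence.* Take $h_\delta=(G+R_\delta)f$, which tends to $Gf$ in $\mathcal H$. By Step 2 and (3.4), $\|F_\delta\|+E_\delta(F_\delta)$ is bounded. Every weak limit point of $F_\delta$ satisfies (3.5) with $h=Gf$. Hence $GF_\delta\to G\Lambda^1Gf=u^{D^1}-Gf$ locally uniformly outside $\overline D$, and $A_{F_\delta}\to A_{\Lambda^1Gf}$ almost everywhere.

In $\{x>0\}\setminus\overline D$ we have $u_\delta=(G+R_\delta)(f+F_\delta)$. By (2.7), $R_\delta F_\delta\to0$ locally uniformly in $\{x>d/2\}$. This proves convergence in front of the lens. Behind it,

$$u_\delta(x-2d,y)=\int\mathsf T\,(A_f+A_{F_\delta})e^{\kappa x+i\xi\cdot y}d\xi\qquad(x<0).$$

This tends to $u^{D^1}$ by Lemma 5, (2.2) and dominated convergence. ∎

## 4. The plane

In this section $D$ is a planar shape. Free solutions and $G$ now refer to $\Delta+\lambda$, for a fixed real $\lambda$. If $\lambda<0$, we use the decaying fundamental solution. Theorem 1 needs only $\lambda=k^2$, and other values are used in §5.

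We use two standard facts from [18, Chapter 3].

- The upper regularization of the supremum of a family of subharmonic functions, or of the upper limit of a sequence of them, is subharmonic, provided the functions are locally uniformly bounded above.
- A logarithmic potential is continuous if its restriction to the support of its measure is continuous (the *continuity principle*).

### 4.1 The weight

**Lemma 9.** *The function $W$ is admissible, is harmonic in $S\setminus\overline D$, and satisfies $|W|\le1$. For some $\beta\in(0,1]$,*

$$W(z)\le C\operatorname{dist}(z,D)^\beta. \tag{4.1}$$

*On each component $D_i$, either $W<0$ or $W\equiv0$. In the latter case, $W$ is continuous near $\overline{D_i}$.*

*Proof.* The constant $-1$ is admissible. Since $D$ is open, so is the upper regularization of $W$, which therefore equals $W$. Poisson modification in a disc of $S\setminus\overline D$ preserves admissibility, so $W$ is harmonic there.

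Let $z_0\in\partial D$ and let $r$ be small. For $z\in B(z_0,r)$, the set $D$ occupies at least a fixed fraction of $B(z,2r)$. The submean inequality gives

$$\sup_{B(z_0,r)}W^+\le(1-c)\sup_{B(z_0,3r)}W^+ .$$

Iteration proves (4.1).

The alternative on $D_i$ is the maximum principle. If $W\equiv0$ in $D_i$, then $W=0$ on $\overline{D_i}$, by (4.1) and upper semicontinuity. Near $\overline{D_i}$, the function $W$ is a harmonic function plus the potential of a measure carried by $\overline{D_i}$. The continuity principle applies. ∎

### 4.2 Two inequalities

In both inequalities below, the frequency affects only the constant, as in [16]. The first is a variant of an observation of Dong [6]. The second comes from the Carleman–Hörmander estimate for $\bar\partial$ [7].

**Lemma 10.**

*(a) If $v$ is a nonzero free solution, then $\log(|v|^2+|\nabla v|^2)+C_\lambda x^2$ is subharmonic.*

*(b) If $\phi$ is locally bounded and subharmonic in $S$, and $v\in C_c^\infty(S)$, then*

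$$\|e^\phi v\|_{L^2}\le C_{\lambda,d}\|e^\phi(\Delta+\lambda)v\|_{L^2}.$$

*Proof.* (a) Sums of log-subharmonic functions are log-subharmonic, so we may take $v$ real. Put $Q=v^2+|\nabla v|^2$. Let $H$ be the trace-free part of the Hessian of $v$, and put $X=(2\operatorname{tr}H^2)^{1/2}$. Then

$$\Delta Q\ge X^2-2|\lambda|Q,\qquad \nabla Q=2H\nabla v+(2-\lambda)v\nabla v.$$

In two dimensions $2|H\nabla v|=X|\nabla v|$. Cauchy–Schwarz therefore gives

$$|\nabla Q|^2\le Q\big(X^2+(2-\lambda)^2|\nabla v|^2\big).$$

Hence $\Delta\log Q\ge-2|\lambda|-(2-\lambda)^2$ where $Q>0$. At zeros of $Q$, the submean inequality is trivial.

(b) By mollification we may take $\phi$ smooth. Put $\psi=\phi+Mx^2$, with $4M=|\lambda|+1$. The operator $B=\bar\partial-(\bar\partial\psi)$ satisfies $B^*B-BB^*=\frac12\Delta\psi\ge M$. So $\|e^\psi\bar\partial v\|^2\ge M\|e^\psi v\|^2$, and by conjugation the same holds for $\partial$.

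Since $\Delta=4\partial\bar\partial$, we get $\|e^\psi\Delta v\|\ge(|\lambda|+1)\|e^\psi v\|$. The claim follows with $C_{\lambda,d}=e^{Md^2}$. ∎

### 4.3 Exposed components

**Proposition 11.** *Let $\tau_j\to\infty$. Let $g_j$ be free solutions in $S$ that are locally uniformly bounded in $D$ and satisfy*

$$|g_j|+|\nabla g_j|\le C\tau_j^Ce^{\tau_jW_0}\quad\text{in }S.$$

*Then $g_j(z)\to0$ wherever $W(z)<0$.*

*Proof.* By Lemma 10(a), the functions

$$\phi_j=\max\Big(-1,\ \frac{\log(|g_j|^2+|\nabla g_j|^2)+C_\lambda x^2}{2\tau_j}\Big)$$

are subharmonic. They are uniformly bounded. Their upper limit is at most $W_0$ in $S$ and, by interior estimates, at most $0$ in $D$. Its upper regularization is thus admissible, and $\limsup\phi_j\le W$. ∎

### 4.4 Hidden components

**Proposition 12.** *Let $\tau_j\to\infty$, and let $F_j\rightharpoonup F$ be sources. Let $p_j$ be entire free solutions, each bounded in $S$ together with its gradient. Suppose that $q_j=GF_j-p_j$ satisfies (2.8) with $\tau=\tau_j$. If $D_i$ is a hidden component and $F^{(i)}$ is the part of $F$ on $\overline{D_i}$, then $GF^{(i)}=0$ outside $\overline{D_i}$.*

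*Proof.* Put $w=GF$. We show that $w$ extends from the exterior across $\overline{D_i}$ as a free solution.

*Step 1: a weighted estimate.* Write $\tau=\tau_j$, and let $\varphi_\ell$ be a radial mollifier at scale $\ell=\tau^{-1/\beta}$. By the mean value property, convolution with $\varphi_\ell$ multiplies free solutions by a constant $c_\ell$, and $c_\ell\to1$. Put

$$\tilde w_j=c_\ell^{-1}\varphi_\ell*GF_j,\qquad \tilde q_j=\tilde w_j-p_j .$$

Then $\tilde w_j\to w$ in $L^2_{\rm loc}$, and $\tilde q_j=q_j$ at distance more than $\ell$ from $D$. The function $(\Delta+\lambda)\tilde q_j$ has $L^2$ norm at most $C/\ell$. By (4.1), it is supported where $\tau W\le C$.

Let $\chi(x)$ be a cutoff equal to $1$ on $[2/\tau,d-2/\tau]$ and supported in $[1/\tau,d-1/\tau]$, with $|\chi'|+|\chi''|\le C\tau^2$. Apply Lemma 10(b) to $\chi\tilde q_j$, with the subharmonic weight

$$\phi=\tau W+x^2-\sqrt{1+y^2}.$$

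This is justified by a further cutoff in $y$, which can be removed because $e^\phi$ decays exponentially. The terms containing derivatives of $\chi$ are $O(\tau^C)$, by (2.8) and $W\le W_0$. Thus, for every compact $K\subset S$,

$$\|e^{\tau W}(\tilde w_j-p_j)\|_{L^2(K)}\le C_K\tau^C. \tag{4.2}$$

In particular,

$$p_j\to w\quad\text{in }L^2_{\rm loc}(\{W>0\}). \tag{4.3}$$

Let $z$ lie in a fixed compact subset of $S$, with $t=W(z)>0$. By (4.1), $W$ is harmonic in $B(z,ct^{1/\beta})$. Since $|W|\le1$, the gradient estimate gives $W\ge t/2$ on $B=B(z,c't^{1+1/\beta})$. By (4.2),

$$\|p_j\|_{L^2(B)}\le C+C\tau^Ce^{-\tau t/2}\le Ct^{-C}.$$

Interior estimates now give, uniformly in $j$,

$$|p_j(z)|+|\nabla p_j(z)|\le C\,W(z)^{-C}. \tag{4.4}$$

*Step 2: a curve around $D_i$.* Let $\Psi$ map the exterior of the unit disc conformally onto the exterior of $D_i$, fixing $\infty$. A Lipschitz Jordan curve is a quasicircle, so $\Psi$ extends to a locally Hölder continuous homeomorphism of the plane [17, Chapter 5].

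By Lemma 9 and Schwarz reflection, $W\circ\Psi$ extends from the outside harmonically across the unit circle. Let $\mu(\theta)$ be the radial derivative of this extension at $e^{i\theta}$. It is real analytic.

We have $\mu\not\equiv0$. Otherwise $W$ would vanish in the connected set $S\setminus\overline D$, contrary to $W\le W_0$.

We also have $\mu\ge0$. If $\mu(\theta)<0$, the subharmonic function $W$ would have a local maximum at $\Psi(e^{i\theta})$ without being locally constant.

So $\mu$ has finitely many zeros $\theta_l$, each of finite order. Put $z_l=\Psi(e^{i\theta_l})$, $Z=\{z_l\}$ and $\omega(z)=\prod_l(z-z_l)$, with $\omega=1$ if there are no zeros. For a small $\epsilon>0$,

$$W\big(\Psi((1+t)e^{i\theta})\big)\ge t\mu(\theta)-Ct^2\ge\tfrac12t\mu(\theta)\qquad(0\le t\le\epsilon\mu(\theta)).$$

Let $\Omega=\Psi(\{re^{i\theta}:0\le r<1+\epsilon\mu(\theta)\})$. Then $\Omega\supset\overline{D_i}\setminus Z$, and $W>0$ on $\overline\Omega\setminus\overline{D_i}$.

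On $\partial\Omega$ we have $W\ge\epsilon\mu^2/2$. The zeros of $\mu$ have finite order and $\Psi$ is Hölder continuous. Therefore

$$W\ge c|\omega|^C\quad\text{on }\partial\Omega. \tag{4.5}$$

*Step 3: removing the singularities.* By (4.4) and (4.5), there is an integer $M$ such that

$$|\omega|^M(|p_j|+|\nabla p_j|)\le C$$

on $\partial\Omega$. By Lemma 10(a) and the maximum principle, the same bound holds in $\Omega$, with a larger constant. A subsequence of $p_j$ thus converges locally uniformly in $\Omega$ to a free solution $p$. By (4.3), $p=w$ in $\Omega\setminus\overline{D_i}$.

Let $U$ be a small smooth neighbourhood of $\overline\Omega$. Define $\hat w=p$ in $\Omega$ and $\hat w=w$ in $U\setminus\overline{D_i}$. This is a free solution in $U\setminus Z$, and $\omega^M\hat w\in L^2(U)$.

Expand $\hat w$ in angular modes around $z_l$, with $r=|z-z_l|$. The singular radial solution of order $\nu\in\mathbb Z$ behaves like $r^{-|\nu|}$, or like $\log r$ if $\nu=0$. By Parseval's identity, only finitely many singular modes occur.

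Suppose that at least one occurs. The leading singular part is then a nonzero function of the form $\alpha\log r$ or $\alpha(z-z_l)^{-\nu}+\alpha'\,\overline{(z-z_l)}^{\,-\nu}$, with $\nu\geq1$. In either case $|\nabla\hat w|\ge c/r$ near $z_l$. But $\hat w=w\in H^1_{\rm loc}$ on an exterior cone with vertex $z_l$, and $1/r$ is not square integrable there.

All the singularities are therefore removable, and $\hat w$ is a free solution in $U$. For $z'\notin\overline U$, let $\Phi$ be the fundamental solution with pole $z'$. Green's formula gives

$$GF^{(i)}(z')=\int_{\partial U}(w\,\partial_\nu\Phi-\Phi\,\partial_\nu w)=\int_{\partial U}(\hat w\,\partial_\nu\Phi-\Phi\,\partial_\nu\hat w)=0.$$

Analytic continuation finishes the proof. ∎

### 4.5 Proof of Theorem 1

Apply Proposition 8, with $D^0$ the union of the hidden components and $D^1$ the union of the exposed ones. Property (P1) follows from (2.8) and Proposition 12.

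For (P2), apply Proposition 11 to each first derivative of $R_{\delta_j}F_j$. These are free solutions bounded in $L^2(D)$, so they are locally uniformly bounded in $D$. The required bound in $S$ follows from (2.7). They thus tend to zero pointwise and locally boundedly in $D^1$. This proves (b), and (a) is a special case.

For (c), suppose that $V$ is subharmonic. The maximum principle for bounded functions gives $V\le W_0$. So $V$ is admissible, and $W=0$ in $D$.

Conversely, suppose that $W=0$ in $D$. By Lemma 9, $W$ is continuous and is harmonic outside $\overline D$. For large $C$ the function $\max(1-Cx,-1)$ is admissible, so $W$ has the boundary values of $V$ on $\partial S$. Hence $V=W$ is subharmonic.

Finally, for smooth $\partial D$, the distribution $\Delta V$ is $\partial_\nu V$ times arc length on $\partial D$. ∎

## 5. Three dimensions: proof of Theorem 2

Let $\delta_j\to0$ and $F_j\rightharpoonup F$, with $E_{\delta_j}(F_j)$ bounded.

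**(a)** We verify (P1) with $D^0=D$. Let $D^*$ be the planar shape in the statement. For $\eta\in\mathbb R$, define

$$\langle F_j^\eta,\phi\rangle=\langle F_j,\phi(x,y_1)e^{-i\eta y_2}\rangle .$$

Then $F_j^\eta\rightharpoonup F^\eta$ in $H^{-1}(\mathbb R^2)$, with supports in $\overline{D^*}$.

Suppose that $\lambda=k^2-\eta^2\ne0$. The amplitude (2.1) of $F_j^\eta$ for the planar operator $\Delta+\lambda$ is $A_{F_j}(\cdot,\eta)$. Put

$$e_j(\eta)=\int_{|\xi_1|>k+1}m(\xi_1)\,|\xi_1|\,|A_{F_j}(\xi_1,\eta)|^2d\xi_1 .$$

Since $m(\xi)|\xi|$ increases with $|\xi|$, we have $\int e_j\,d\eta\le CE_{\delta_j}(F_j)^2$. By Fatou's lemma, for almost every $\eta$ there is a subsequence along which $e_j(\eta)$ is bounded.

Fix such an $\eta$ and such a subsequence. The proof of (2.8) does not involve $\mathsf R$. It uses only (2.1), (2.2), local integrability of the amplitude, the bound on $E_\delta$, and $\operatorname{Re}\kappa\le|\xi|+C$. It therefore applies to $F_j^\eta$ and $\Delta+\lambda$, with $e_j(\eta)$ in place of $E_\delta^2$.

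By Proposition 12, $F^\eta$ is non-radiating, so $A_F(\cdot,\eta)=0$. Thus $A_F=0$ almost everywhere, and $F$ is non-radiating. Proposition 8 shows that the object is cloaked.

**(b)** We verify (P2) with $D^1=D$, using the classical transmutation by the wave equation. Let $g_j=R_{\delta_j}F_j$, and suppose that $\nabla g_j$ converges weakly in $L^2(D)$. By interior estimates it converges in $C^\infty_{\rm loc}(D)$, and the limit is real analytic.

Fix a multi-index $\alpha\ne0$ and write $\partial^\alpha g_j=\int B_j(\xi)e^{-\kappa x+i\xi\cdot y}d\xi$. Define

$$\Theta_j(x,y,t)=\int B_j(\xi)e^{-\kappa x+i\xi\cdot y}\cos(t|\xi|)\,d\xi,\qquad 
\tilde g_j(x,t)=\Theta_j(x,0,t).$$

Since $\kappa^2-|\xi|^2+k^2=0$, the function $\tilde g_j$ is a planar free solution with $\lambda=k^2$. By (2.7), it satisfies the growth bound of Proposition 11.

For fixed $x$, the function $\Theta_j$ solves the wave equation in $(y,t)$, with initial data $(\partial^\alpha g_j(x,\cdot),0)$. Poisson's formula gives

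$$|\tilde g_j(x,t)|\le C\sup_{|y|\le|t|}\big(|\partial^\alpha g_j(x,y)|+|t|\,|\nabla_y\partial^\alpha g_j(x,y)|\big).$$

As $(x,t)$ ranges over a compact subset of $D^*$, the points $(x,y)$ on the right stay in a compact subset of $D$. So the $\tilde g_j$ are locally uniformly bounded in $D^*$.

Since $D^*$ is exposed, Proposition 11 gives $\partial^\alpha g_j(x,0)=\tilde g_j(x,0)\to0$ for $x\in J$. This holds for every $\alpha\ne0$. The limit of $\nabla g_j$ thus vanishes to infinite order at a point of the connected set $D$, and so it is zero. Proposition 8 shows that the object is perfectly imaged. ∎

## 6. The examples and the cylindrical lens

**Proof of Corollary 3.** By Theorems 1 and 2, it is enough to decide which planar shapes are hidden. In (b) with $n=3$, we use a thin circular cylinder in $D$ that contains the disc. Let

$$\mathcal G(z,z_0)=-\log|z-z_0|+\mathcal R(z,z_0)$$

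be the Green function of $S$, with $\mathcal R$ smooth.

(a) Let $B$ be a closed disc centred at $z_0$ and contained in the cloaking region. For small $\epsilon>0$, the subharmonic function $\phi=W_0-\epsilon\mathcal G(\cdot,z_0)$ is positive near $\partial B$. Replace $\phi$ by $\max(\phi,0)$ in $B$. The result is subharmonic, is at most $W_0$, and vanishes on a disc around $z_0$. For any shape contained in that disc, it is admissible and shows that all components are hidden.

(b) Let the segment be $\{x_0\}\times[-L,L]$, with $L=3d/2$. On the rectangle $(x_0,d)\times(-L,L)$, consider the harmonic function

$$H=-\frac{x-x_0}{d-x_0}+\frac2{L^2}\big(y^2+(x-x_0)(d-x)\big).$$

It is at least $0$ on $x=x_0$, at least $-1$ on $x=d$, and at least $1$ on $|y|=L$. Hence $W\le H$, and

$$W(x,0)\le(x-x_0)\Big(-\frac1d+\frac8{9d}\Big)<0\qquad(x_0<x<d).$$

Some of these points lie in $D$, so $D$ is exposed.

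(c) Let $z_0=(x_0,0)$ be the centre, with polar coordinates $(r,\theta)$ around it. Put $t=\gamma\rho\log(d/\rho)$, so that $\frac d2W_0=t-r\cos\theta$. Consider

$$t-r\cos\theta-\frac{t\,\mathcal G(z,z_0)}{\log(1/\rho)+\mathcal R(z_0,z_0)}+\rho^2\,\partial_{x_0}\mathcal G(z,z_0).$$

This function is bounded and harmonic in $S\setminus\overline D$, and it equals $\frac d2V$ on $\partial S$. On $r=\rho$ it is $O(\rho^2)$, together with its first two $\theta$-derivatives.

By the maximum principle and rescaled boundary estimates, its normal derivative on $r=\rho$ differs from that of $\frac d2V$ by $O(\rho)$. Hence

$$\tfrac d2\,\partial_\nu V=\gamma-2\cos\theta+o(1)\qquad(\rho\to0),$$

uniformly in $\theta$. Now apply Theorem 1(c). ∎

**Proof of Theorem 4.** For $k=0$ the problem is conformally invariant, and the shell becomes a slab with $y\in\mathbb R/2\pi\mathbb Z$. We keep $G$ as the Newtonian potential in the $\zeta$-plane, so Lemma 7 is unchanged.

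Expanding $\log|\zeta-\zeta'|$ gives (2.1) with a sum over $\xi\in\mathbb Z\setminus\{0\}$ in place of the integral, plus the constant $GF|_{\zeta=0}$. This constant passes through the shell unchanged and is not reflected. We include it in $p$. The coefficients $\mathsf R$ and $\mathsf T$ are the same as before, so §§2–3 hold with sums in place of integrals.

In §4, the function $x$, the operators $\partial$ and $\bar\partial$, and mollification are all defined on the cylinder. We omit the term $\sqrt{1+y^2}$ and the cutoff in $y$.

Because the complement of $\overline D$ is connected, each $\overline{D_i}$ is a closed Jordan domain that does not contain $\zeta=0$. A neighbourhood of it therefore lifts to the $(x,y)$-plane. The construction of $\hat w$ in Proposition 12 takes place in this lift.

The proofs of Theorem 1(c) and Corollary 3(a),(c) apply as written, with the Green function of the periodic strip. ∎

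## References

1. K. Alexopoulos, *Phase transitions and sharp localisation in anomalous localised resonance*, arXiv:2611.13936.
2. G. Alessandrini, *Strong unique continuation for general elliptic equations in 2D*, J. Math. Anal. Appl. 386 (2012), 669–676.
3. H. Ammari, G. Ciraolo, H. Kang, H. Lee, G. W. Milton, *Spectral theory of a Neumann–Poincaré-type operator and analysis of cloaking due to anomalous localized resonance*, Arch. Ration. Mech. Anal. 208 (2013), 667–692.
4. G. Bouchitté, B. Schweizer, *Cloaking of small objects by anomalous localized resonance*, Quart. J. Mech. Appl. Math. 63 (2010), 437–463.
5. O. P. Bruno, S. Lintner, *Superlens-cloaking of small dielectric bodies in the quasistatic regime*, J. Appl. Phys. 102 (2007), 124502.
6. R.-T. Dong, *Nodal sets of eigenfunctions on Riemann surfaces*, J. Differential Geom. 36 (1992), 493–506.
7. L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965), 89–152.
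8. A. Kirsch, N. Grinberg, *The Factorization Method for Inverse Problems*, Oxford University Press, 2008.
9. R. V. Kohn, J. Lu, B. Schweizer, M. I. Weinstein, *A variational perspective on cloaking by anomalous localized resonance*, Comm. Math. Phys. 328 (2014), 1–27.
10. R. C. McPhedran, G. W. Milton, *A review of anomalous resonance, its associated cloaking, and superlensing*, C. R. Physique 21 (2020), 409–423.
11. G. W. Milton, N.-A. P. Nicorovici, *On the cloaking effects associated with anomalous localized resonance*, Proc. R. Soc. A 462 (2006), 3027–3059.
12. G. W. Milton, N.-A. P. Nicorovici, R. C. McPhedran, K. Cherednichenko, Z. Jacob, *Solutions in folded geometries, and associated cloaking due to anomalous resonance*, New J. Phys. 10 (2008), 115021.
13. H.-M. Nguyen, *Cloaking using complementary media in the quasistatic regime*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016), 1509–1518.
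14. H.-M. Nguyen, *Cloaking an arbitrary object via anomalous localized resonance: the cloak is independent of the object*, SIAM J. Math. Anal. 49 (2017), 3208–3232.
15. H.-M. Nguyen, *Cloaking property of a plasmonic structure in doubly complementary media and three-sphere inequalities with partial data*, arXiv:1912.09098.
16. H.-M. Nguyen, L. H. Nguyen, *Cloaking using complementary media for the Helmholtz equation and a three spheres inequality for second order elliptic equations*, Trans. Amer. Math. Soc. Ser. B 2 (2015), 93–112.
17. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
18. T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.
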